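\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newcommand{\G}{\Gamma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\M}{\mathcal M}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Res}{Res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}

\begin{document}
\title{Webs and first integrals at arbitrary singular points of Levi-flat hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every germ of a real analytic Levi-flat hypersurface, dicritical or not, is tangent to a singular holomorphic web with a multiple-valued meromorphic first integral. We give sharp bounds for the degree of the web and show that the defining function is a resultant. At a dicritical point the leaves are parametrized by the real points of a compact Riemann surface.
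\end{abstract}

\maketitle

\section{Introduction}

We study the extension of the Levi foliation across the singularities of a real analytic Levi-flat hypersurface. Earlier work on the local structure of these singularities includes \cite{Bru1,Bru2,BuGo,CL,Fe,Le1,PSS,SS}.

Let $\G$ be a real analytic subset of dimension $2n-1$ of a domain in $\C^n$, and let $\G^*$ be the set of points near which it is a real analytic manifold of that dimension. If $\G$ is Levi-flat, then $\G^*$ carries the {\it Levi foliation} $\mathcal L$ by complex hypersurfaces. Brunella \cite{Bru1} observed that $\mathcal L$ need not extend to a singular holomorphic foliation. He proved that it extends near the lift of $\overline{\G^*}$ to the projectivized cotangent bundle. He asked \cite[\S2]{Bru1} whether the resulting differential equation is always algebraic in the derivatives, that is, whether $\mathcal L$ always extends to a {\it singular web}. After a partial result of Fern\'andez-P\'erez \cite{Fe}, Shafikov and Sukhov \cite[Theorem 1.1]{SS} proved this, and constructed a first integral, when $\G$ is real algebraic or the singular point is not {\it dicritical}. A point is dicritical if it lies in the closure of infinitely many leaves. To our knowledge the general dicritical case has remained open. Our first result removes both hypotheses.

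\begin{theorem}\label{t.1}
Let $\G$ be a real analytic Levi-flat hypersurface in a domain of $\C^n$, $n\ge2$, and let $0\in\overline{\G^*}$. Then near the origin $\mathcal L$ extends to a singular holomorphic $d$-web $\mathcal W$ which has a $d$-valued meromorphic first integral. If the germ of $\G$ is irreducible and its minimal defining function has order $\mu$ at $0$, then $\mathcal W$ can be chosen irreducible. It is then unique, and
\begin{itemize}
\item[(a)] $d\le\mu/2$ if $0$ is dicritical;
\item[(b)] $d\le\mu$ if $0$ is not dicritical.
\end{itemize}
\end{theorem}

Webs and their first integrals are defined in Section~\ref{s.webs}. Both bounds are attained for every $d$ (Example~\ref{e.sharp}). The extension fails for subanalytic hypersurfaces, and it fails in every real codimension greater than one, even for real analytic submanifolds (Examples~\ref{e.sub} and~\ref{e.codim}).

Cerveau and Lins Neto \cite{CL} proved that a germ of a foliation tangent to a real analytic Levi-flat hypersurface has a meromorphic first integral. They conjectured an analogue for webs; see \cite{DF} for an account and partial results. Theorem~\ref{t.1} gives this analogue. Irreducibility is needed, because any foliation can be superposed on a tangent web.

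\begin{cor}\label{c.CL}
An irreducible germ of a singular holomorphic web which is tangent to a germ of a real analytic Levi-flat hypersurface has a multiple-valued meromorphic first integral.
\end{cor}

Our second result recovers the hypersurface itself from a holomorphic family of leaves.

\begin{theorem}\label{t.2}
Let $\G$ be an irreducible germ at $0\in\C^n$ of a real analytic Levi-flat hypersurface. There exist a polydisc $U\ni0$, a Riemann surface $T$ with an antiholomorphic involution $\sigma$ whose fixed point set $T_\R$ is nonempty, and an irreducible complex hypersurface $Y\subset U\times T$, proper and generically $m$-to-one over $U$, with the following properties. Put $L_t=\{z:(z,t)\in Y\}$.
\begin{itemize}
\item[(a)] If $0$ is dicritical, then $T$ is compact and every $L_t$ contains $0$. Otherwise $T$ is a disc and $\sigma(t)=\bar t$.
\item[(b)] One has
$$
\overline{\G^*}\cap U=\bigcup_{t\in T_\R}L_t,\qquad \G\cap U=\bigcup_{t\in T}\left(L_t\cap L_{\sigma(t)}\right).
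$$
\item[(c)] There is a holomorphic $2m\times m$ matrix $A(z)$ such that $\det({\rm Re}\,A(z),{\rm Im}\,A(z))$ is a minimal defining function of $\G$.
\end{itemize}
\end{theorem}

By (c), every such germ is the preimage of a real algebraic hypersurface under a holomorphic map. For hypersurfaces in projective space swept out by hyperplanes, Lebl \cite{Le2} had shown that a degenerate singularity forces algebraicity. Part (b) also describes the ``umbrella handle'' $\G\setminus\overline{\G^*}$. Whether the handle must be Levi-flat is left open in \cite[\S1]{Le1}. We settle this for irreducible germs.

\begin{cor}\label{c.handle}
In the setting of Theorem~\ref{t.2}, every open subset of $\G\cap U$ which is a real analytic CR manifold, of any dimension, is Levi-flat.
\end{cor}

Like \cite{SS}, we work with Segre varieties. At a dicritical point the Weierstrass theorem cannot be used to eliminate their parameter. However, all Segre varieties then pass through the origin, so the preparation theorem does apply {\it formally, over the field of meromorphic functions of the parameter}. The coefficients of a suitable factor turn out to be first integrals.

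\section{Background: complexification and Segre varieties}

Unless stated otherwise, $\G$ is an irreducible Levi-flat germ of dimension $2n-1$ at the origin. Representatives are taken in a polydisc $U$ centred at $0$, which we shrink when necessary. We write $\OO_z$, $\OO_w$, $\OO_{z,w}$ for the rings of convergent power series, and set
$$
k=\Frac\OO_z,\qquad k'=\Frac\OO_w,\qquad w'=(w_1,\dots,w_{n-1}).
$$

\subsection{Complexification}
A {\it minimal defining function} $\rho(z,\bar z)$ is a real generator of the ideal of $\G$. Its complexification $\rho(z,w)$ is irreducible in $\OO_{z,w}$. It divides every germ $h$ such that $h(z,\bar z)$ vanishes on an open subset of $\G^*$ having $0$ in its closure; see \cite{BuGo} or \cite[\S3]{Le1}. Put
$$
V=\{\rho(z,w)=0\},\qquad \OO_V=\OO_{z,w}/(\rho),\qquad \M=\Frac\OO_V .
$$
The formula $h^*(z,w)=\overline{h(\bar w,\bar z)}$ defines an antilinear involution of the field $\M$.

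A property holds at a {\it generic} point if it holds outside a nowhere dense complex analytic subset. Such a subset of $V$ meets $\{w=\bar z\}$ in real dimension at most $2n-2$. Hence a generic property on $V$ holds at $(z,\bar z)$ for a dense set of $z\in\G^*$.

\subsection{Segre varieties}
The Segre variety of a point $q$ is $Q_q=\{z:\rho(z,\bar q)=0\}$. Pinchuk, Shafikov and Sukhov \cite{PSS} proved that the origin is dicritical if and only if $\dim Q_0=n$. As $\rho$ is real, this means that
\begin{equation}\label{e.dicr}
\rho(z,0)\equiv0\quad\text{and}\quad\rho(0,w)\equiv0 .
\end{equation}
We use dicriticality only in this form.

In the dicritical case let $\nu\ge1$ be the order of $\rho$ as a power series in $w$ over $\OO_z$. By symmetry each monomial of $\rho$ has degree at least $\nu$ in $z$ as well, so
\begin{equation}\label{e.numu}
2\nu\le\mu .
\end{equation}
In the nondicritical case let $\nu$ be the order of the series $\rho(0,w)$. In either case we choose linear coordinates in which $w_n^\nu$ occurs in the series in question. Comparing orders shows that $\rho$ does not divide $\rho_{w_n}$. Thus $\rho_{w_n}$ and $\rho_{z_n}=\rho_{w_n}^*$ are nonzero in $\M$.

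\section{Singular webs and first integrals}\label{s.webs}

\subsection{Webs}
We follow the terminology of \cite{SS}. A {\it singular $d$-web} $\mathcal W$ in $U$ is given by an analytic set $W\subset\PP T^*U$ of pure dimension $n$. Each component of $W$ is required to project onto $U$, the projection to be generically $d$-to-one, and the contact form to be integrable on the regular part of $W$. The web is {\it irreducible} if $W$ is irreducible over every small polydisc centred at $0$.

The web {\it extends} $\mathcal L$, or is {\it tangent} to $\G$, if $W$ contains the complex tangent hyperplane $H_z(\G)$ for every $z\in\G^*\cap U$. Each leaf of $\mathcal L$ then lifts to a Legendrian submanifold contained in $W$. A {\it $d$-valued meromorphic first integral} is a hypersurface in $U\times\C P^1$, generically $d$-to-one over $U$, whose local branches are first integrals of the $d$ local foliations of the web.

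\subsection{The field of first integrals}
For $j=1,\dots,n-1$ put $p_j=-\rho_{z_j}/\rho_{z_n}$ and
$$
D_j=\frac{\partial}{\partial z_j}+p_j\frac{\partial}{\partial z_n},\qquad
D_j'=\frac{\partial}{\partial w_j}+p_j^*\frac{\partial}{\partial w_n}.
$$
These vector fields annihilate $\rho$, so they are derivations of $\M$. They span the complexified Levi foliation, which is also used in \cite{CL,Bru2}. Define the fields
$$
F=\{h\in\M: D'_jh=0\text{ for all }j\},\qquad K=\{h\in F: D_jh=0\text{ for all }j\}.
$$
Then $k\subset F$ and $K=F\cap F^*$.

On $\G^*\cap\{\rho_{z_n}\neq0\}$ the fields $D_j$ span the $(1,0)$ tangent bundle, and the $D_j'$ are their conjugates. Up to sign, the Levi form has the entries $\partial\rho([D'_i,D_j])=\rho_{z_n}D'_ip_j$. Hence Levi-flatness is equivalent to
\begin{equation}\label{e.levi}
p_1,\dots,p_{n-1}\in F .
\end{equation}

We often use the following fact, obtained by differentiating the minimal equation.
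\begin{itemize}
\item[(D)] {\it Let a derivation $\delta$ of a field preserve a subfield $E$, and let $h$ be algebraic over $E$ with $\delta h=0$. Then $\delta$ annihilates the coefficients of the monic minimal polynomial of $h$ over $E$.}
\end{itemize}

For the rest of this section suppose that $[F:k]<\infty$. The integral closure $B$ of $\OO_z$ in $F$ is the local ring of a normal germ $(S,0)$, finite over $(\C^n,0)$, with field of meromorphic functions $F$. Each $\partial/\partial z_i$ extends uniquely to a derivation $\partial_i$ of $F$, and $\partial_i$ preserves every intermediate field. By uniqueness $D_j=\partial_j+p_j\partial_n$ on $F$. So $D_j$ preserves $F$, by \eqref{e.levi}. If $\phi\in K\setminus\C$, then by (D) not all $\partial_i\phi$ vanish. Therefore
\begin{equation}\label{e.slope}
\partial_n\phi\ne0,\qquad p_j=-\partial_j\phi/\partial_n\phi .
\end{equation}
In particular, any two elements of $K$ have proportional differentials on $S$.

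Let $P_\phi\in\OO_z[\tau]$ be the minimal polynomial of $\phi$ over $k$, normalized to have coprime coefficients. It defines a hypersurface $Z_\phi\subset U\times\C P^1$. This hypersurface is irreducible, since a proper component would give a factor of $P_\phi$.

\begin{prop}\label{p.crit}
Suppose that $[F:k]<\infty$ and $K\ne\C$. Then $\mathcal L$ extends to an irreducible $d$-web with $d\le[F:k]$, which has a $d$-valued meromorphic first integral. It is a component of every web extending $\mathcal L$.
\end{prop}

\begin{proof}
Let $E=k(p_1,\dots,p_{n-1})\subset F$ and $d=[E:k]$. The derivations $D_j$ preserve $E$. Take $\phi\in K\setminus\C$. By (D) its minimal polynomial over $E$ has coefficients in $K$. They are not all constant, so there is a nonconstant $f\in K\cap E$. By \eqref{e.slope} we have $k(f)=E$.

Let $f_1,\dots,f_d$ be the local branches of $Z_f$, and let $W$ be the closure of the set of points $(z,[df_i(z)])$ for generic $z$. It is the image of $Z_f$ under a meromorphic map over $U$, so it is analytic and irreducible by the proper mapping theorem. It has $d$ sheets because $f\in k(p_1,\dots,p_{n-1})$. On each sheet the contact form is proportional to $df_i$. Thus $W$ is a web with first integral $Z_f$.

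At a generic point of $V$, the function $f$ equals some $f_i(z)$. Hence \eqref{e.slope} gives $H_z(\G)\in W$ for a dense set of $z\in\G^*$, and by continuity for all of them. If $W_1$ is another extension, then $W\cap W_1$ contains a real manifold of dimension $2n-1$. It therefore has complex dimension $n$, and $W\subset W_1$.
\end{proof}

\section{Proof of Theorem~\ref{t.1}, the dicritical case}\label{s.dicr}

\subsection{A finiteness lemma}
Let $\kappa$ be a field of characteristic zero and $x=(x_1,\dots,x_n)$. Call a Noetherian local ring $\mathcal A$ {\it admissible} if $\kappa[x]\subset\mathcal A\subset\kappa[[x]]$, its maximal ideal is generated by $x_1,\dots,x_n$, and it is stable under all $\partial/\partial x_i$. Its completion is then $\kappa[[x]]$. So $\mathcal A$ is regular, hence factorial, and $\kappa[[x]]$ is flat over $\mathcal A$. The next lemma is a local analogue of the finiteness of the field of constants of an algebraic function field.

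\begin{lemma}\label{l.key}
Let $f$ be a prime element of order $\ell\ge1$ in an admissible ring $\mathcal A$, and let $E=\Frac(\mathcal A/(f))$.
\begin{itemize}
\item[(a)] For every irreducible factor $f_1$ of $f$ in $\kappa[[x]]$, the field $E$ embeds naturally in $\hat E=\Frac(\kappa[[x]]/(f_1))$. Every derivation of $\kappa[[x]]$ annihilating $f$ induces a derivation of $\hat E$.
\item[(b)] The elements of $E$ annihilated by all $\delta_{ij}=f_{x_j}\partial/\partial x_i-f_{x_i}\partial/\partial x_j$ form an extension of $\kappa$ of degree at most $\ell$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) If $h\in\mathcal A\setminus(f)$, then $h$ is not a zero divisor in $\mathcal A/(f)$. By flatness it is not one in $\kappa[[x]]/(f)$, so $f_1$ does not divide $h$. This gives the embedding. Write $f=f_1^eq$ with $q$ prime to $f_1$. If $\delta f=0$, then $eq\,\delta f_1=-f_1\delta q$, so $f_1$ divides $\delta f_1$.

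(b) A linear change of $x$ preserves the span of the $\delta_{ij}$, so we may assume that $x_n^\ell$ occurs in $f$. Then $f_{x_n}\ne0$ in $E$. Up to a unit, $f_1$ is a Weierstrass polynomial in $x_n$ of degree at most $\ell$. Hence $\hat E$ has degree at most $\ell$ over $\Lambda=\Frac\kappa[[x_1,\dots,x_{n-1}]]$. For $i<n$ the derivation $\delta_{in}/f_{x_n}$ of $\hat E$ restricts to $\partial/\partial x_i$ on $\Lambda$.

The common kernel of these derivations in $\Lambda$ is $\kappa$. Indeed, if it contains a reduced fraction $a/b$, then $b$ divides all its partial derivatives. Comparing orders, $b$ is a unit, and so $a/b$ is a constant. By (D), each element annihilated by the $\delta_{ij}$ has degree at most $\ell$ over $\kappa$. The primitive element theorem completes the proof.
\end{proof}

\subsection{From Segre varieties to first integrals}
Assume \eqref{e.dicr}. The localization of $\OO_{z,w}$ at the prime ideal $(w_1,\dots,w_n)$ is admissible, with $\kappa=k$ and $x=w$. By \eqref{e.dicr}, $\rho$ belongs to this ideal, so it remains prime in the localization. Lemma~\ref{l.key} applies with $E=\M$ and gives
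\begin{equation}\label{e.fin}
[F:k]\le\nu .
\end{equation}
Fix an irreducible factor of $\rho$ in $k[[w]]$, and let $\hat\M\supset\M$ be the corresponding field. By \eqref{e.fin} we have $F[[w]]=F\otimes_kk[[w]]$. The maps of $F$ and $k[[w]]$ into $\hat\M$ therefore define a homomorphism
$$
\varepsilon:F[[w]]\longrightarrow\hat\M .
$$

\begin{lemma}\label{l.G}
The kernel of $\varepsilon$ is generated by a Weierstrass polynomial $G\in K[[w']][w_n]$. Not all coefficients of $G$ lie in $\C$.
\end{lemma}

\begin{proof}
The kernel is prime and contains $\rho$. So it contains an irreducible factor $G$ of $\rho$ in $F[[w]]$, which we take to be a Weierstrass polynomial in $w_n$. The domain $F[[w]]/(G)$ is finite over $k[[w']]$, so each of its nonzero ideals meets $k[[w']]$ nontrivially. Since $\varepsilon$ is injective on $k[[w']]$, the kernel equals $(G)$.

The operator $\rho_{z_n}\partial/\partial z_j-\rho_{z_j}\partial/\partial z_n$ acts on $k[[w]]$ and annihilates $\rho$. By Lemma~\ref{l.key}(a), $D_j$ extends to $\hat\M$, and for $a\in k[[w]]$ we have $D_j\varepsilon(a)=\varepsilon(\partial_ja)+p_j\varepsilon(\partial_na)$. Since $p_j\in F$, this can be written as
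$$
D_j\,\varepsilon\Big(\sum a_Jw^J\Big)=\varepsilon\Big(\sum (D_ja_J)\,w^J\Big).
$$
By the Leibniz rule the same formula holds on $F[[w]]$. Thus applying $D_j$ to the coefficients of $G$ gives an element of $(G)$. This element is a polynomial in $w_n$ of smaller degree than $G$, so it is zero. Hence the coefficients of $G$ lie in $K$.

Write $\rho=GQ$ in $F[[w]]$. If $G\in\C[[w]]$, then applying $\partial_n$ to the coefficients gives $\rho_{z_n}=G\,\partial_nQ\in\ker\varepsilon$. This is impossible, since $\rho_{z_n}\ne0$ in $\M$.
\end{proof}

Thus $K\ne\C$. Proposition~\ref{p.crit}, with \eqref{e.fin} and \eqref{e.numu}, proves Theorem~\ref{t.1} for irreducible dicritical germs.

\section{Proof of Theorem~\ref{t.1}, the nondicritical case}\label{s.nondicr}

Here the existence of the web and of a first integral is due to \cite{SS}. For the bound on $d$, and for Theorem~\ref{t.2}, we need a more precise statement. For a holomorphic function $h$ we write $\bar h(w)=\overline{h(\bar w)}$.

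\begin{prop}\label{p.res}
Suppose that $0$ is not dicritical. Then $m=[F:k]$ is finite and $K\neq\C$. There is an irreducible Weierstrass polynomial $P\in\OO_z[\tau]$ of degree $m$ such that, up to a unit,
\begin{equation}\label{e.res}
\rho(z,w)=\Res_\tau\big(P(z,\tau),\bar P(w,\tau)\big).
\end{equation}
\end{prop}

\begin{proof}
{\it Step 1.} Let $\mathcal P\in\OO_{z,w'}[w_n]$ be the Weierstrass polynomial of $\rho$, and let $\Lambda=\Frac\OO_{z,w'}$. Then $\M=\Lambda(w_n)$ has degree $\nu$ over $\Lambda$, and $D'_j=\partial/\partial w_j$ on $\Lambda$. By (D), the minimal polynomial over $\Lambda$ of any element of $F$ has coefficients in $k$. Hence $m\le\nu$ and $[F\Lambda:\Lambda]=m$. The field $F\Lambda$ is the field of meromorphic functions on the normal germ $S\times(\C^{n-1},0)$.

Let $G$ be the minimal polynomial of $w_n$ over $F\Lambda$. Its coefficients are integral over $\OO_{z,w'}$, hence holomorphic on this germ. Comparing degrees, $\mathcal P$ is the product of the $m$ conjugates of $G$. The derivations $D_j$ annihilate $w_n$ and act on $F\Lambda$ as meromorphic vector fields on the factor $S$. By (D), all Taylor coefficients of $G$ with respect to $w$ lie in $B_0=B\cap K$. They are not all constant, because $\mathcal P$ depends on $z$.

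{\it Step 2.} We show that $B_0=\C\{t\}$ for some $t$; compare the factorization of first integrals in \cite{MM}. Take a nonconstant $h\in B_0$ with $h(0)=0$. Then $\C\{h\}\subset B_0$. Choose a holomorphic germ $\gamma:(\C,0)\to(S,0)$ such that, for $s\ne0$, the point $\gamma(s)$ is smooth and $h(\gamma(s))\ne0$. For small $s\neq0$ we have $dh\neq0$ at $\gamma(s)$, so by \eqref{e.slope} every $a\in B_0$ is a function of $h$ near that point. Hence $a\circ\gamma=0$ implies $a=0$.

Thus $B_0$ embeds in $\C\{s\}$, which is finite over $\C\{h\}$. Moreover $B_0$ is integrally closed, because $B$ is. So it is the local ring of a normal curve germ, that is, $B_0=\C\{t\}$.

An element of $K$ which is integral over $\OO_V$ is integral over $\OO_{z,w'}$. Its minimal polynomial then has coefficients in $\OO_{z,w'}\cap k=\OO_z$. Hence $B_0$ consists of the elements of $K$ integral over $\OO_V$, and $B_0^*=B_0$. Replacing $t$ by $t+t^*$ or $i(t-t^*)$, we may assume that $t^*=t$.

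{\it Step 3.} We can now write $G=G(w,t)$ for a power series $G(w,\tau)$. This series converges, as one sees by restricting to $\gamma$, parametrized so that $t\circ\gamma$ is a power of $s$. Let $t_1(z),\dots,t_m(z)$ be the values of $t$ on the sheets of $S$. Then
$$
\mathcal P(z,w)=\prod_{i=1}^mG(w,t_i(z)).
$$
Since $\mathcal P$ has no multiple roots, the $t_i$ are distinct. So $P(z,\tau)=\prod(\tau-t_i(z))$ is the minimal polynomial of $t$ over $k$. As $t^*=t$, the minimal polynomial of $t$ over $k'$ is $\bar P(w,\tau)$.

Consider the substitution $\tau\mapsto t$ from $\C\{w,\tau\}$ to the normalization of $\OO_V$. Weierstrass division in $\tau$ shows that its kernel is generated by $\bar P$. Division in $w_n$ shows that it is generated by $G$. Hence $G$ and $\bar P$ differ by a unit, and \eqref{e.res} follows.
\end{proof}

Let $A(z)$ be the $2m\times m$ matrix whose columns are the coefficient vectors of $\tau^iP(z,\tau)$, $0\le i<m$. By Sylvester's formula, up to a unit,
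\begin{equation}\label{e.det}
\rho(z,w)=\det\big(A(z),\bar A(w)\big).
\end{equation}
At the origin the two blocks coincide, so the matrix has corank $m$. Hence $\mu\ge m$, and Proposition~\ref{p.crit} gives a web with $d\le m\le\mu$.

If the germ of $\G$ is reducible, take the union of the distinct webs attached to its components of dimension $2n-1$, and the union of their first integrals. This completes the proof of Theorem~\ref{t.1}. Corollary~\ref{c.CL} follows from the last assertion of Proposition~\ref{p.crit}.

\section{Proof of Theorem~\ref{t.2}}

Given $T$, $\sigma$ and $Y$, put $Y'=\{(w,t):(\bar w,\sigma(t))\in Y\}$. Let $Y_z,Y'_w\subset T$ and $L_t,L'_t\subset U$ be the fibres of $Y$ and $Y'$. The main point is to obtain the following property:
\begin{equation}\label{e.V}
\begin{gathered}
V=\{(z,w):Y_z\cap Y'_w\ne\varnothing\},\\
\text{and } Y_z\cap Y'_w\text{ is a single point for generic }(z,w)\in V.
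\end{gathered}
\end{equation}

In the nondicritical case let $T$ be the unit disc and $Y=\{P=0\}$. Then \eqref{e.V} follows from \eqref{e.res} and \eqref{e.det}, since two common roots would force corank at least two, and so $d\rho=0$. Part (c) follows from \eqref{e.det} and the identity
$$
\det(A,\overline A)=(-2i)^m\det({\rm Re}\,A,{\rm Im}\,A).
$$
Part (b) is proved for both cases in Section~\ref{s.real}. In the other subsections the origin is dicritical.

\subsection{Existence of a parametrizing compact curve}

\begin{lemma}\label{l.T}
For every $\phi\in K\setminus\C$ one has $P_\phi(0,\tau)\equiv0$. The field $K$ is the field of meromorphic functions of a compact Riemann surface $T$.
\end{lemma}

\begin{proof}
By \eqref{e.fin} and symmetry, $\phi$ is also algebraic over $k'$. Let $P'\in\OO_w[\tau]$ be its irreducible polynomial. The resultant of $P_\phi$ and $P'$ vanishes in $\M$. So it is divisible by $\rho$, and by \eqref{e.dicr} it vanishes for $z=0$. Regard both polynomials as binary forms. If $P_\phi(0,\cdot)\not\equiv0$, then one of its finitely many zeros in $\C P^1$ is a zero of $P'(w,\cdot)$ for all $w$. This contradicts the irreducibility of $P'$, as $\phi\notin\C$.

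By the primitive element theorem we can choose $\phi\in K\setminus\C$ with $kK=k(\phi)$. The localization of $\OO_z[\tau]$ at $(z_1,\dots,z_n)$ is admissible, with $\kappa=\C(\tau)$ and $x=z$. By the first assertion, $P_\phi$ is a prime element of it. Apply Lemma~\ref{l.key}, with $E=k(\phi)$. The derivation $\delta_{ij}$ agrees on $k$, and hence on $E$, with
$$
-\frac{\partial P_\phi}{\partial\tau}(z,\phi)\,\big((\partial_j\phi)\,\partial_i-(\partial_i\phi)\,\partial_j\big).
$$
By \eqref{e.slope} it annihilates $K$. Therefore $K$ is finite over $\C(\phi)$.
\end{proof}

The involution of $K$ has the form $\psi^*=\overline{\psi\circ\sigma}$ for an antiholomorphic involution $\sigma$ of $T$. The inclusion $K\subset F$ defines a nonconstant meromorphic map from $S$ to $T$. Let $Y\subset U\times T$ be the image of its graph. It is a hypersurface, irreducible over every small polydisc, and generically finite over $U$. Let $m$ be its degree. No $L_t$ equals $U$.

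The map ${\rm id}\times\phi$ sends $Y$ onto $Z_\phi$, which contains $\{0\}\times\C P^1$ by Lemma~\ref{l.T}. Hence $Y_0=T$, which proves (a). More precisely:
\begin{equation}\label{e.branch}
\text{each local component of $Y$ at a point $(0,t_0)$ contains the germ of $\{0\}\times T$.}
\end{equation}
Otherwise that component would be finite over a smaller polydisc $U_1$. It would then be a closed hypersurface in $U_1\times T$ properly contained in $Y$, contrary to irreducibility.

Consider the Noetherian rings $R=\OO_z\otimes_\C K$ and $R'=\OO_w\otimes_\C K$. Their elements are meromorphic functions near $\{0\}\times T$, with poles over finitely many points of $T$. Let $\mathfrak p$ and $\mathfrak p'$ be the kernels of the multiplication maps $R\to\M$ and $R'\to\M$. By construction they consist of the elements vanishing on $Y$ and on $Y'$, respectively.

The inclusion $K\subset\M$ defines a meromorphic map $\theta$ from $V$ to $T$. It factors through $S$, and $\theta(\bar w,\bar z)=\sigma(\theta(z,w))$. Hence $\theta(z,w)\in Y_z\cap Y'_w$ at generic points of $V$. Since $T$ is compact, $Y_z\cap Y'_w\ne\varnothing$ at all points of $V$.

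\subsection{The complexification as a fibre product}

\begin{prop}\label{p.prod}
Let $h\in\OO_{z,w}\otimes_\C K$ have image zero in $\M$. If $U$ is small enough, then $h(z,w,t)=0$ whenever $z\in L_t$, $w\in L'_t$, and $h$ has no pole over $t$.
\end{prop}

\begin{proof}
{\it Step 1: a formal identity.} The ideal $\mathfrak p$ is nonzero and meets $\OO_z$ trivially. As $k\otimes_\C K$ has Krull dimension one, $\mathfrak p$ has height one. Since $Y_0=T$, it is contained in $(z_1,\dots,z_n)R$. The localization of $R$ at the latter ideal is admissible with $\kappa=K$, hence factorial. Let $\Pi\in\mathfrak p$ generate $\mathfrak p$ in this localization. Then $\mathfrak p\subset\Pi\,K[[z]]$.

Let $G$ be as in Lemma~\ref{l.G}, and divide $h$ by $G$ in $R[[w]]$. The image of $h$ in $F[[w]]$ lies in $\ker\varepsilon=(G)$. By the uniqueness of division, all coefficients of the remainder lie in $\mathfrak p$. Consequently
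\begin{equation}\label{e.ideal}
h\in(\Pi,G)\,K[[z,w]].
\end{equation}

{\it Step 2: all but finitely many $t$.} Let $\ell$ be the order of $\Pi$ in $K[[z]]$. After a linear change of $z$, the coefficient of $z_n^\ell$ in $\Pi$ is nonzero. Remove from $T$ the zeros of this coefficient and the poles of the finitely many elements of $K$ used to write $h$ and $\Pi$. Call the remaining set $T^\circ$, and let $K^\circ\subset K$ be the ring of functions holomorphic on it. For every $K^\circ$-algebra $C$, formal Weierstrass division by $\Pi$ is possible and unique in $C[[z]]$. It therefore commutes with homomorphisms of such algebras.

Take $C=\OO(U)\otimes K^\circ$, a ring of functions of $(w,t)$, and write
$$
h=q\,\Pi+\sum_{I:\,i_n<\ell}r_I(w,t)\,z^I,\qquad r_I\in C.
$$
Map $C$ into $K[[w]]$. Since $G$ does not depend on $z$, \eqref{e.ideal} shows that $G$ divides each $r_I$ there. Thus $\varepsilon(r_I)=0$, which means that $r_I\in\mathfrak p'$. So all $r_I$ vanish on the irreducible set $Y'$.

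Now evaluate at $t\in T^\circ$ and $w\in L'_t$. We find that $\Pi(\cdot,t)$ divides $h(\cdot,w,t)$ in $\C[[z]]$, hence in $\OO_z$. Let $L_t^0$ be the union of the irreducible components of $L_t$ that pass through $0$. We have shown that
\begin{equation}\label{e.gen}
h(\cdot,\cdot,t)=0\ \text{ on }L^0_t\times L'_t,\qquad t\in T^\circ .
\end{equation}

{\it Step 3: arbitrary $t$.} Fix $t_0\in T$ and a local coordinate $t$. Multiplying $h$ by a power of $t-t_0$, we may assume that it is holomorphic near $(0,0,t_0)$. After a linear change of $w$, the set $Y'$ is defined near $(0,t_0)$ by a square-free Weierstrass polynomial $\Pi'(w,t)$ in $w_n$. Divide:
$$
h=q'\,\Pi'+r,\qquad r=\sum_J r'_J(z,t)\,w^J .
$$
For $c\ne t_0$ close to $t_0$, the discriminant of $\Pi'(\cdot,c)$ is not identically zero. So \eqref{e.gen} gives $r(z,\cdot,c)\equiv0$ for all $z\in L_c$ sufficiently close to $0$.

Let $Y_1$ be a local component of $Y$ at $(0,t_0)$. By \eqref{e.branch}, the slice $Y_1\cap\{t=c\}$ has an $(n-1)$-dimensional germ at $(0,c)$, and each $r'_J$ vanishes on it. An analytic set of dimension at most $n-1$ near $(0,t_0)$ cannot contain all these germs, because it has only finitely many components. Hence $r'_J$ vanishes on $Y_1$. This holds for all $J$ and all $Y_1$, which proves the proposition near $(0,0,t_0)$. The compactness of $T$ finishes the proof.
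\end{proof}

Taking $h=\rho$ gives the remaining inclusion in the first line of \eqref{e.V}. For the second line, let $\psi_1,\psi_2$ generate $K$. The map $(\psi_1,\psi_2)$ is holomorphic and injective outside a finite set $\Theta\subset T$. Write $\psi_i=a_i/b_i$ in $\M$, with $a_i,b_i\in\OO_{z,w}$, and apply Proposition~\ref{p.prod} to $b_i(z,w)\psi_i(t)-a_i(z,w)$. A generic point of $V$ lies outside $\{b_1b_2=0\}$ and outside the sets $L_t\times L'_t$, $t\in\Theta$. At such a point the values of $\psi_1$ and $\psi_2$ on $Y_z\cap Y'_w$ are prescribed. This proves \eqref{e.V}.

\subsection{Real points}\label{s.real}
We deduce (b) from \eqref{e.V}, in both cases. Since $Y'_{\bar z}=\sigma(Y_z)$, the formula for $\G$ is immediate. For a dense set of $z\in\G^*$, the $\sigma$-invariant set $Y_z\cap\sigma(Y_z)$ is a single point, which must lie in $T_\R$. Hence $T_\R$ is nonempty, and so it is a real analytic curve. By properness, $\overline{\G^*}\cap U\subset\bigcup_{t\in T_\R}L_t$.

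Conversely, let $z^0\in L_{t_0}$ with $t_0\in T_\R$. Outside an analytic subset of dimension at most $n-1$, the set $Y$ is locally the graph of a holomorphic submersion $\alpha$ with values in $T$. Near $(z^0,t_0)$, this exceptional subset contains no open piece of $L_t\times\{t\}$ with $t\ne t_0$. By Hurwitz's theorem, $L_t$ has points tending to $z^0$ as $t\to t_0$ in $T_\R$. Hence $z^0$ is a limit of points lying on real hypersurfaces $\alpha^{-1}(T_\R)\subset\G$. These are contained in $\overline{\G^*}$, since $\dim(\G\setminus\G^*)\le2n-2$. This proves (b).

\subsection{The determinant}
It remains to prove \eqref{e.det} in the dicritical case. We use the classical expression of a resultant through a twisted Koszul complex; cf.\ \cite{GKZ}. Let $I_z$ and $I'_w$ be the restrictions of $\OO(-Y)$ and $\OO(-Y')$ to $\{z\}\times T$ and $\{w\}\times T$. These are line bundles of degree $-m$. They come with maps $s_z:I_z\to\OO_T$ and $s'_w:I'_w\to\OO_T$, whose zero sets are $Y_z$ and $Y'_w$.

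Let $g$ be the genus of $T$. As $T_\R$ is infinite, it contains distinct points $q_0,\dots,q_g$ such that no nonzero holomorphic $1$-form vanishes at all of $q_1,\dots,q_g$. By the Riemann--Roch theorem, $N=\OO(q_1+\dots+q_g-q_0)$ has $H^0=H^1=0$. Put $M=N\otimes I_0^{-1}\otimes(I'_0)^{-1}$. By semicontinuity,
\begin{equation}\label{e.acyc}
H^0(M\otimes I_z\otimes I'_w)=H^1(M\otimes I_z\otimes I'_w)=0,\qquad z,w\in U .
\end{equation}
The bundles $M\otimes I_z$ and $M$ contain such bundles as subsheaves, so their first cohomology vanishes. Thus $h^0(M\otimes I_z)=m$ and $h^0(M)=2m$. By Grauert's theorem on cohomology of constant dimension \cite{GR}, the spaces $H^0(M\otimes I_z)$ form a holomorphic vector bundle over $U$. Choose a frame for it.

The involution $\sigma$ lifts antilinearly to $M$, since it preserves $N$ and exchanges $I_0$ and $I'_0$. Choose a basis of $H^0(M)$ fixed by this lift. Let $A(z)$ be the matrix of $s_z:H^0(M\otimes I_z)\to H^0(M)$. In the conjugate frame $s'_w$ has the matrix $\bar A(w)$. Put $\Delta=\det(A(z),\bar A(w))$.

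If $Y_z\cap Y'_w=\varnothing$, the kernel of $(a,b)\mapsto s_za+s'_wb$ is $H^0(M\otimes I_z\otimes I'_w)=0$. By \eqref{e.V}, $\Delta$ has no zeros outside $V$.

Near a generic point of $V$, each of $Y$ and $Y'$ consists of $m$ disjoint graphs of submersions, say $\alpha_i(z)$ and $\beta_i(w)$. By \eqref{e.V} exactly one coincidence occurs at that point, say $\alpha_1=\beta_1$. Evaluation at the points $\alpha_i(z)$ identifies the cokernel of $A(z)$ with $\C^m$. By \eqref{e.acyc}, it also identifies $H^0(M\otimes I'_w)$ with $\C^m$. Under these identifications $s'_w$ becomes the diagonal matrix with entries $s'_w(\alpha_i(z))$. So $\Delta$ is locally a unit times $\alpha_1(z)-\beta_1(w)$, and it vanishes to first order on $V$. Hence $\Delta$ is a unit times $\rho$. This proves (c) and completes the proof of Theorem~\ref{t.2}.

\begin{proof}[Proof of Corollary~\ref{c.handle}]
Let $X$ be such a manifold. We may assume that $\dim X<2n-1$, so that $X$ is disjoint from $\overline{\G^*}$. For $z\in X$ the fibre $Y_z$ misses $T_\R$, and hence is finite. Its cardinality is lower semicontinuous and at most $m$. It is therefore locally constant on a dense open subset of $X$, and it suffices to work near a point $z^0$ of this subset.

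Near each point over $z^0$, the set $Y$ is given by a Weierstrass polynomial in $t$. For $z\in X$ this polynomial has only one root, which equals the mean of its roots. Hence $Y_z=\{\alpha_1(z),\dots,\alpha_l(z)\}$ for $z\in X$, where the maps $\alpha_i$ are holomorphic near $z^0$ in $\C^n$ and have disjoint images. By (b) and analyticity, $\alpha_i=\sigma\circ\alpha_j$ on $X$ near $z^0$ for some $i,j$.

The differential of $\alpha=\alpha_i|_X$ is thus both linear and antilinear on the complex tangent bundle $H(X)$, so $H(X)\subset\ker d\alpha$. By (b), each nonempty level set $\{\alpha=t\}$ coincides near $z^0$ with the complex analytic set $L_t\cap L_{\sigma(t)}$. On the dense open set where $\alpha$ has maximal rank, the level sets are therefore complex manifolds. There $H(X)=\ker d\alpha$, which is integrable.
\end{proof}

\section{Examples and Remarks}

\begin{ex}[Brunella \cite{Bru1}]
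The equation of the hypersurface $\{y_2^2=4(y_1^2+x_2)y_1^2\}\subset\C^2$, where $z_j=x_j+iy_j$, is the resultant \eqref{e.res} for $P=(\tau+z_1)^2-z_2$, up to a constant. The roots $-z_1\pm\sqrt{z_2}$ are nonreal and conjugate exactly when $y_1=y_2=0$ and $x_2<0$. This set is the handle. It is noted in \cite{SS} that the real values of the first integral miss the handle. The second formula in Theorem~\ref{t.2}(b) recovers it from pairs of conjugate values. $\diamond$
\end{ex}

\begin{ex}\label{e.sharp}
The bounds in Theorem~\ref{t.1} are sharp. For $d=1$ take ${\rm Im}\,z_2=0$ and ${\rm Im}(z_1\bar z_2)=0$. For $d\ge2$ let
$$
P_1=\tau^d+z_1\tau+z_2,\qquad P_2=z_1\tau^d+z_1^2\tau+z_2 .
$$
Each defines a hypersurface in $\C^2\times\C P^1$ which is smooth along its connected fibre over $0$. So both are irreducible over $k$. For $z_1=w_1$ the resultant of $P_1$ and $\bar P_1$ is $\pm(z_2-w_2)^d$. The resultant of $P_2$ and $\bar P_2$ has initial form $\pm(z_1w_2-z_2w_1)^d$.

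The curves $\{P_i(\cdot,\tau)=0\}$, with $\tau$ real and small, lie in an irreducible component $\G_i$ of the real zero set of the resultant. This component satisfies \eqref{e.levi}, so it is Levi-flat. We have $\mu\le d$ for $\G_1$ and $\mu\le2d$ for $\G_2$, and $\G_2$ is dicritical. The slopes of the curves are $-\tau$ and $z_2/z_1-z_1\tau$, respectively. Each slope generates $k(\tau)$, so both webs have degree $d$. Hence equality holds in (b) for $\G_1$ and in (a) for $\G_2$. Products with $\C^{n-2}$ give examples in all dimensions. $\diamond$
\end{ex}

\begin{rem}
Theorem 1.2 of \cite{SS} treats {\it algebraically parametrized} hypersurfaces
$$
\{z:H(z,\zeta)=0\text{ for some }\zeta,\ |\zeta|=1\},
$$
where $H$ is a Laurent polynomial in $\zeta$ with holomorphic coefficients. For every irreducible real analytic Levi-flat germ, $\overline{\G^*}$ is contained in such a set. Indeed, choose a nonconstant $\phi\in K$ with $\phi^*=\phi$. Then $\psi=(\phi-i)/(\phi+i)$ has modulus one on a dense subset of $\G^*$, and we can take $H=P_\psi$.
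\end{rem}

\begin{ex}[cf.\ \cite{Bru1}]\label{e.sub}
Real analyticity cannot be weakened to subanalyticity. Consider the union of the curves $z_2=\zeta z_1+e^\zeta z_1^2$, $|\zeta|=1$, which belongs to a family introduced by Brunella. A tangent web would give a nonzero $\Phi\in\OO_z[p]$ such that
$$
\Phi(z_1,\zeta z_1+yz_1^2,\zeta+2yz_1)=\sum_j z_1^j\,\Phi_j(\zeta,y)
$$
vanishes for $y=e^\zeta$. The $\Phi_j$ are polynomials, so they vanish identically. The substitution has generic rank three, so $\Phi=0$, a contradiction. $\diamond$
\end{ex}

\begin{rem}
Theorem~\ref{t.1} carries over to the Levi-flat sets of \cite{Bru1,PSS2}. These are irreducible real analytic germs $X\subset\C^N$ of dimension $2n-1$ whose regular part is foliated by complex manifolds of dimension $n-1$. Brunella \cite[\S2]{Bru1} proved that the regular part, and hence $X$, lies in a complex analytic germ $\hat X$ of dimension $n$. We take $\hat X$ irreducible and choose a finite map $\pi:\hat X\to\C^n$.

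Then $\pi\times\bar\pi$ maps the complexification of $X$ finitely onto an irreducible hypersurface $V$. The real points of $V$ form a hypersurface $\G\supset\pi(X)$. The identities $D'_ip_j=0$ hold at generic points of $\pi(X)$, hence on $V$, so $\G$ is Levi-flat. Pulling back its web and first integral by $\pi$ gives a web on $\hat X$ which extends the Levi foliation of $X$ and has a multiple-valued meromorphic first integral.
\end{rem}

\begin{ex}\label{e.codim}
There is no analogous theorem when the Levi foliation has higher codimension. Gong and Lebl \cite{GL} showed that in codimension two it need not extend as a foliation. The following example, in the spirit of the surface without intrinsic complexification in \cite{Bru1}, shows that it need not extend as a web. Let
$$
X=\{z\in\C^3: z_2=z_1(\bar z_1+z_3e^{\bar z_1})\}.
$$
This is a real analytic submanifold of codimension two. Near the origin it is generic and Levi-flat where $z_1\ne0$. Its leaves are the complex lines in $X$ on which $z_1$ is constant, with slope $p=dz_2/dz_3=z_1e^{\bar z_1}$.

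Suppose that their tangents lie in a three-dimensional analytic subset of $\PP TU$. Then $p$ satisfies an equation $\Phi(z,p)=0$ with $0\ne\Phi\in\OO_z[p]$. Replace $\bar z_1$ by an independent variable $v$, and split $\Phi$ into parts $\Phi_j$ homogeneous in $(z_1,z_2,p)$. We obtain
$$
\Phi_j(1,\,v+z_3e^v,\,z_3,\,e^v)\equiv0 .
$$
For fixed $z_3$ the functions $v+z_3e^v$ and $e^v$ are algebraically independent. So all $\Phi_j$ vanish, a contradiction. The same argument applies to $X\times\R^a\times\C^b$. This gives counterexamples in $\C^n$ of every real codimension $c$ with $2\le c<n$. $\diamond$
\end{ex}

\end{document}
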